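# Longest Queue Drop Is an Optimal Online Algorithm for Shared-Memory Switches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Longest Queue Drop (LQD) is the standard policy for managing the buffer of a shared-memory switch. Its competitive ratio was known to lie between 1.469 and 1.684, and it was not known whether another policy does better. We prove that LQD is optimal: for every buffer size $M$ and every number of ports $N$, no deterministic online algorithm has a smaller competitive ratio. For $M\ge N$, randomization can improve the ratio by a factor of at most $1+1/\lfloor M/N\rfloor$.

We also determine the optimal ratio to within 2.6%. LQD is $e/(e-1)$-competitive, where $e/(e-1)<1.582$, and no algorithm, even a randomized one, is $1.5422$-competitive. If the buffer capacity may vary over time, the optimal ratio is exactly $e/(e-1)$, and LQD attains it. The proofs are self-contained and use no computer calculations.

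## 1. Introduction

### The problem

A switch has $N$ output ports. Each port has a queue, and the queues share a buffer that holds $M$ packets. Each time step $t=0,1,2,\dots$ has two phases.

- **Arrival.** Any finite number of packets arrive one at a time, each addressed to a port. After each arrival the algorithm may discard packets, including stored ones, and it must keep at most $M$.
- **Transmission.** Every nonempty queue transmits one packet.

An instance $I$ is a finite arrival sequence. Let $A(I)$ be the (expected) number of packets that algorithm $A$ transmits, and let $\mathrm{OPT}(I)$ be the offline optimum. The competitive ratio of $A$ is $\sup_I \mathrm{OPT}(I)/A(I)$. Randomized algorithms face an oblivious adversary. Allowing an additive constant would not affect our lower bounds, because instances can be repeated after the buffer drains.

This is the model of [2]. The papers [4, 5] let the algorithm see all arrivals of a step before it decides. We call such algorithms *batch algorithms*. Every online algorithm is in particular a batch algorithm.

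LQD [11] accepts every packet. If the buffer then exceeds its capacity, LQD discards a packet from a longest queue. A *run* of LQD is an execution with arbitrary tie-breaking.

### Previous results

Hahne, Kesselman and Mansour [7] (see also [1]) showed that the ratio of LQD lies between $\sqrt2$ and $2$. They also proved a lower bound of $4/3$ for all deterministic algorithms. Closing these gaps is a long-standing open problem in buffer management [6].

Antoniadis, Englert, Matsakis and Veselý [2] broke the barrier of 2 with the upper bound $1.6918$. Davydow and Nikolenko [5] repaired a step in that proof and improved the bound to $1.683652$.

Bochkov, Davydow, Gaevoy and Nikolenko [4] proved lower bounds of $\sqrt2$ for all deterministic algorithms and $1.44546$ for LQD. The bound for LQD was raised to $1.46929591$ in [5].

Tight results were known only for two ports [9]. A claimed upper bound of $3/2$ was withdrawn [10]. According to [2, 5], randomized algorithms had not been analyzed.

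### New results

Our main theorem turns any instance that is hard for LQD into an equally hard instance for any other algorithm.

**Theorem 1 (optimality).** Fix $M$, $N$, an instance $I$, and any run of LQD on $I$. All instances below have the same $M$ and $N$.

**(a)** For every deterministic online algorithm $A$ there is an instance $I'$ with
$$\mathrm{OPT}(I')\ge \mathrm{OPT}(I)\qquad\text{and}\qquad A(I')\le \mathrm{LQD}(I).$$

**(b)** If $M\ge N$, there is a random instance $I'$ that always satisfies $\mathrm{OPT}(I')\ge\mathrm{OPT}(I)$, and on which every randomized batch algorithm $A$ has
$$\mathbb E\,A(I')\le\Bigl(1+\frac1{\lfloor M/N\rfloor}\Bigr)\mathrm{LQD}(I).$$

By (a), LQD has the smallest competitive ratio among deterministic online algorithms for every $M$ and $N$, whichever way it breaks ties. By (b), the benefit of randomization and batching vanishes as $M/N\to\infty$.

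The next two theorems bound the optimal ratio.

**Theorem 2 (upper bound).** Every run of LQD on every instance satisfies
$$\mathrm{OPT}(I)\le \frac e{e-1}\,\mathrm{LQD}(I).$$

**Theorem 3 (lower bound).** Let $c_*=1.5422\ldots$ be the unique solution $c>1$ of
$$c\ln c-(c-1)\ln(c-1)=1.$$
For $N\ge2$ and $M\ge N^2$, every randomized batch algorithm has competitive ratio at least $c_*-O(1/\log N)$.

In particular, no algorithm is $3/2$-competitive. Taken over all $M$ and $N$, the bounds compare as follows.

| Bound | Previous | This paper |
|---|---|---|
| Upper bound (LQD) | 1.683652 [5] | $e/(e-1)=1.5819\ldots$ |
| Lower bound, LQD | 1.46929591 [5] | $1.5422\ldots$ |
| Lower bound, deterministic algorithms | $\sqrt2$ [4] | $1.5422\ldots$ |
| Lower bound, randomized algorithms | not studied | $1.5422\ldots$ |

Theorem 2 also holds in a more general model with *variable capacity*. Here a capacity $M_t\ge1$ is announced at the start of step $t$, and any excess packets must be discarded at once. LQD discards them one at a time from a longest queue.

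**Theorem 4 (variable capacity).** With variable capacity, LQD is $e/(e-1)$-competitive. Every randomized batch algorithm has ratio at least $e/(e-1)-O(1/N)$, even if it knows the capacities in advance.

We do not determine the numerical value of the optimal ratio for fixed capacity. It lies in $[c_*,\,e/(e-1)]$.

### Related ideas

The last overflow of a queue is a central notion in [2], and it is central here too. The adversary of [4] stops feeding the algorithm's shortest queue, and [5] relabels ports to transfer a lower bound between tie-breaking rules of LQD. Theorem 1 extends such relabelling to arbitrary instances and algorithms. Its form parallels the minimax theorem of [3] for water-filling in fractional allocation, a setting without departures or evictions. The random elimination order in Section 5 follows the classical lower bound for online matching [8].

## 2. Preliminaries

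This section allows variable capacity. For fixed capacity, put $M_t=M$. We write $z^+=\max(z,0)$.

Let $a_q(t)$ be the number of packets that arrive for port $q$ in step $t$. An offline schedule is described by its queue lengths $y_q(t)$ just before each transmission phase. Nonnegative integers $y_q(t)$, with $y_q(-1)=0$, describe a feasible schedule exactly when
$$y_q(t)\le (y_q(t-1)-1)^+ +a_q(t)\qquad\text{and}\qquad \sum_q y_q(t)\le M_t. \tag{1}$$

Fix a run of LQD. Let $x_q(t)$ be its queue lengths just before the transmission phase of step $t$, and let $h_t=\max_q x_q(t)$. The following terms always refer to this run.

- Port $q$ *loses* in step $t$ if LQD discards a packet of $q$ in that step.
- A step is *congested* if some port loses in it.
- Port $q$ is *idle* in step $t$ if $x_q(t)=0$.
- Cutting the time axis after every idle step of $q$ divides it into the *sessions* of $q$.

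Thus, in a session $[b,f]$, the port transmits in steps $b,\dots,f-1$ and is idle in step $f$. We allow $b=f$.

**Lemma 5.** In a congested step $t$ we have $\sum_q x_q(t)=M_t$. Every port $q$ that loses in step $t$ has $x_q(t)\ge h_t-1$.

*Proof.* After the first discard of the step the buffer stays full, so each later arrival causes a discard. Processing such an arrival cannot increase the maximum queue length: a queue that exceeds the previous maximum is the unique longest queue and loses a packet.

Just after the last discard from $q$ in this step, no queue is longer than $q$ by more than one. For the rest of the arrival phase, $q$ does not shrink and the maximum does not grow. ∎

## 3. LQD is optimal

In this section the capacity is fixed. We call the ports of $I$ *roles*. While building $I'$, we maintain a bijection $\pi$ from roles to the ports of $I'$. Let $\pi_t$ be its value in the transmission phase of step $t$, and let $\pi_{-1}$ be the identity. A port of $I'$ is *flooded* in a step if it receives at least $M$ packets in that step.

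**Lemma 6.** Suppose that for every step $t$ and role $q$, at least one of the following holds:

1. Port $\pi_t(q)$ is flooded in step $t$.
2. We have $\pi_t(q)=\pi_{t-1}(q)$, and this port receives at least $a_q(t)$ packets in step $t$.

Then $\mathrm{OPT}(I')\ge\mathrm{OPT}(I)$.

*Proof.* Let $y$ be an optimal schedule for $I$. In step $t$, keep $y_q(t)$ packets at port $\pi_t(q)$. This satisfies (1) for $I'$ in both cases, and it transmits as many packets as $y$. ∎

We run $A$ on $I'$ alongside LQD on $I$. At any moment, let $x_q$ be the length of LQD's queue $q$, and let $z_q$ be the length of $A$'s queue at port $\pi(q)$. Put
$$\Delta_q=z_q-x_q .$$
Let $\ell$ be the number of packets transmitted so far by $A$, minus the number transmitted so far by LQD.

### 3.1 Proof of Theorem 1(a)

We replay the run of LQD one event at a time. At any moment, the *key* $\kappa_q$ of role $q$ is defined as follows. If LQD is still going to discard a packet of $q$ during the current session of $q$, then $\kappa_q=\infty$. Otherwise $\kappa_q$ is the last step of that session.

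For $u\in\mathbb Z\cup\{\infty\}$, put
$$S_u=\ell+\sum_{q:\ \kappa_q\le u}\Delta_q .$$
We maintain the invariant
$$S_u\le0\quad\text{for all }u\in\mathbb Z. \tag{2}$$
It holds initially. Taking $u=-1$ gives $\ell\le0$, so once both buffers have drained we obtain $A(I')\le\mathrm{LQD}(I)$. A discard by $A$ can only decrease the sums $S_u$.

**Transmission in step $t$.** The idle roles have key $t$, and all other roles have larger keys.

Let $u\ge t$. A transmission by either algorithm from a role with key at most $u$ leaves $S_u$ unchanged. LQD transmits from every other role, so those roles cannot increase $S_u$. Hence $S_u\le0$ still holds for $u\ge t$.

Idle roles have $\Delta_q\ge0$. Therefore $\ell\le S_t\le0$, which gives (2) for $u<t$. The idle roles now begin new sessions and their keys increase. This only removes nonnegative terms from the sums.

**Arrival of a packet for role $q$.** Send a packet to port $\pi(q)$, and let both algorithms respond.

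If LQD discards nothing, no $\Delta_j$ increases. If it discards from role $v$, then only $\Delta_v$ can increase, and $\kappa_v$ was infinite before the discard. So (2) can fail only if this is the last discard in the session of $v$, which makes $\kappa_v$ finite. In that case we pause the replay and perform the following repair.

**Repair.** Let $S_u^-$ be the sum $S_u$ with the term $\Delta_v$ omitted. At the start of the repair,
$$S_u^-\le0\quad\text{for all }u\in\mathbb Z. \tag{3}$$
LQD has just discarded from a longest queue, and its buffer is full. Its state and the value $\ell$ stay fixed during the repair. So throughout the repair,
$$x_j\le x_v+1\ \text{ for all } j,\qquad\text{and}\qquad S_\infty\le\ell\le0. \tag{4}$$

First send $M$ packets to port $\pi(v)$. This preserves (3). Then repeat the following while (2) fails.

By (3), a violation $S_u>0$ forces $u\ge\kappa_v$ and $\Delta_v\ge1$. Let $k$ be the least key, possibly $\infty$, such that $S_u\le0$ for all $u$ with $k\le u\le\infty$. It exists because the largest key has this property, by (4).

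We have $k>\kappa_v$. By minimality of $k$, the sum $S$ is positive at the key preceding $k$. Hence some role $j$ has $\kappa_j=k$ and $\Delta_j\le-1$. There are two cases.

- *Port $\pi(j)$ has received fewer than $M$ packets during this repair.* Send it one more packet. Only $\Delta_j$ can increase, and by at most one. This can raise $S_u^-$ only for $u\ge k$, where we had $S_u^-=S_u-\Delta_v\le-1$. So (3) is preserved.

- *Port $\pi(j)$ has received $M$ packets during this repair.* Exchange $\pi(v)$ and $\pi(j)$. Before the exchange, (4) gives $z_j\le x_j-1\le x_v$. So after it, $\Delta_v\le0$. For $u<k$, the sum $S_u^-$ is unchanged, and $S_u\le S_u^-\le0$. For $u\ge k$, the sum $S_u$ contains both roles and is unchanged. Thus (2) holds and the repair ends.

The first case occurs at most $NM$ times, so the repair terminates and $I'$ is finite.

We exchange only ports that are flooded in the current step. A role that takes part in no exchange during a step keeps its port, and that port receives all of the role's packets. Lemma 6 therefore gives $\mathrm{OPT}(I')\ge\mathrm{OPT}(I)$. ∎

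### 3.2 Proof of Theorem 1(b)

**Weights.** Let $T$ be the last step with an arrival in $I$. We define weights $w_q(t),\bar w_q(t)\in[0,1]$ backwards in time, starting from $\bar w_q(T+1)=1$. For $t=T,\dots,0$, put
$$w_q(t)=\begin{cases}1&\text{if $q$ is idle in step $t$},\\ \bar w_q(t+1)&\text{otherwise.}\end{cases}$$

If $t$ is not congested, put $G_t=\emptyset$ and $\mu_t=0$. Otherwise, consider all sets of roles that contain every role losing in step $t$. Let $G_t$ be such a set with the smallest average of $w_q(t)$, and let $\mu_t$ be this average. By minimality:

- $w_q(t)\ge\mu_t$ for every $q\notin G_t$;
- $w_q(t)\le\mu_t$ for every $q\in G_t$ that does not lose in step $t$.

Finally, put
$$\bar w_q(t)=\begin{cases}0&\text{if }q\in G_t,\\ w_q(t)-\mu_t&\text{otherwise.}\end{cases}$$
Note that $0\le\bar w_q(t)\le w_q(t)$. It follows that $w_q(t)=0$ whenever $q$ loses in a later step of the session containing $t$.

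**The instance.** In step $t\le T$, port $\pi_{t-1}(q)$ receives $M$ packets if $q\in G_t$, and $a_q(t)$ packets otherwise. We then obtain $\pi_t$ by permuting the ports of the roles in $G_t$ uniformly at random, independently of everything before. This distribution does not depend on $A$, and Lemma 6 applies to every outcome.

**Analysis.** Write $\Delta_q$ for the differences at the start of step $t$. Write $\Delta'_q=z_q-x_q(t)$ for the differences after the arrival phase and the permutation. With $\ell$ taken at the start of the step, put
$$\Phi_t=\ell+\sum_q\bar w_q(t)\Delta_q,\qquad \Psi_t=\ell+\sum_q w_q(t)\Delta'_q .$$

LQD's buffer is full in a congested step, so $\mu_t\sum_q\Delta_q'\le0$. For $q\notin G_t$, LQD discards nothing from $q$, so $\Delta'_q\le\Delta_q$. Therefore
$$\Psi_t\le \ell+\sum_q(w_q(t)-\mu_t)\Delta'_q\le\Phi_t+\sum_{q\in G_t}(w_q(t)-\mu_t)\Delta'_q .$$

The coefficients in the last sum add up to zero. After the random permutation, $\mathbb E z_q$ is the same for all $q\in G_t$. So the expectation of that sum equals
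$$\sum_{q\in G_t}(w_q(t)-\mu_t)\,(h_t-x_q(t)).$$
A term here can be positive only if $q$ loses in step $t$ and in no later step of its session. By Lemma 5, such a term is at most 1. Let $P_t$ be the number of sessions whose last loss occurs in step $t$. We have shown that
$$\mathbb E\Psi_t\le\mathbb E\Phi_t+P_t .$$

Now consider the transmission phase. If $q$ is not idle, then $\bar w_q(t+1)=w_q(t)$, and the transmissions from $q$ change the potential by $0$ or by $-(1-w_q(t))$. If $q$ is idle, its weight is 1, so a transmission by $A$ changes nothing. Its weight is then replaced by $\bar w_q(t+1)\le1$, while its difference is nonnegative. Hence $\Phi_{t+1}\le\Psi_t$.

We have $\Phi_0=0$. No packets arrive after step $T$, and all weights $\bar w_q(T+1)$ equal 1. Thus
$$\mathbb E\,A(I')-\mathrm{LQD}(I)\le\mathbb E\Phi_{T+1}\le\sum_tP_t .$$

Just after the last discard of a session, its queue holds at least $\lceil (M+1)/N\rceil-1=\lfloor M/N\rfloor$ packets. LQD transmits all of them in that session. So $\sum_tP_t\le \mathrm{LQD}(I)/\lfloor M/N\rfloor$. ∎

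## 4. LQD is $e/(e-1)$-competitive

We prove Theorem 2 with variable capacity, which also gives the upper bound in Theorem 4. Put $c=e/(e-1)$, so that
$$\int_0^1\frac{d\xi}{c-\xi}=1. \tag{5}$$

Fix a run of LQD and an optimal schedule $y$. Let $n_u$ be the number of packets LQD transmits in step $u$. Let $Z(t)$ be the number of packets OPT transmits before step $t$, minus the corresponding number for LQD.

We will cut time at certain congested steps, called checkpoints, and bound the growth of $Z$ from one checkpoint to the next. A suitable random choice of checkpoints then charges at most $(c-1)n_u$ to each step $u$ in expectation.

### 4.1 Major sessions

For a session $[b,f]$, let $d$ be the last congested step $t$ with $t+h_t-1\le f$. Call the session *major* if $d$ exists and $d\ge b$.

Congested steps have $h_t\ge1$, so $d\le f$. Every major session therefore contains a congested step, and there are finitely many major sessions. Number those of all ports $1,\dots,K$ in nondecreasing order of $f$, and write $b_k,d_k,f_k$ for their parameters. Then
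$$b_k\le d_k\le f_k,\qquad d_1\le\dots\le d_K .$$
We also put $d_0=f_0=0$.

**Lemma 7.** Every loss occurs in a major session. The losses of session $k$ occur no later than step $d_k$.

*Proof.* Let $t$ be the last step of a session $[b,f]$ in which its port loses. By Lemma 5 the port then holds at least $h_t-1$ packets, and it transmits all of them before step $f$. So $t+h_t-1\le f$, which gives $d\ge t\ge b$. ∎

For a step $u$ and $0\le k\le K$, define
$$R_u(k)=|\{j>k: b_j\le u\}|,$$
$$F(u)=|\{j\ge1:f_j\le u\}|,\qquad D(u)=|\{j\ge1:d_j\le u\}| .$$
All three are nondecreasing in $u$, and $F(u)\le D(u)$. The number of major sessions that transmit in step $u$ is
$$r_u:=R_u(F(u))\le n_u .$$

### 4.2 The bound from one checkpoint

**Lemma 8.** For $0\le k\le K$ and every step $t'\ge d_k$,
$$Z(t')-Z(d_k)\le\sum_{d_k\le u<t'}R_u(k)+\sum_{t'\le u<f_k}n_u-\sum_{f_k\le u<t'}r_u . \tag{6}$$

*Proof.* Put $t=d_k$. The case $t'=t$ is trivial, so let $t'>t$.

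For $u\ge f_k$, the difference $R_u(k)-r_u$ counts the indices $j>k$ with $f_j\le u$. Hence the right side of (6) equals
$$\sum_{t\le u<f_k}R_u(k)+\sum_{j>k}(t'-f_j)^+ +\sum_{t'\le u<f_k}\bigl(n_u-R_u(k)\bigr). \tag{7}$$

Define the *gain* of a port over a set of steps as the number of packets OPT transmits from it, minus the number LQD transmits from it. Only idle steps can contribute positively. Let $g_q$ be the gain of port $q$ over $[t,t')$, so that $\sum_qg_q=Z(t')-Z(t)$.

Let $j(q)$ be the earliest major session of $q$ with index greater than $k$. Put $p_q=(t'-f_{j(q)})^+$. If there is no such session, put $p_q=0$ and regard session $j(q)$ as starting at infinity. The sum $\sum_qp_q$ is at most the middle term of (7).

Suppose first that $k=0$. Port $q$ loses nothing before session $j(q)$, so until then LQD's queue is at least as long as OPT's. During that session LQD transmits until step $f_{j(q)}$. Hence $g_q\le p_q$, and (6) follows.

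Now let $k\ge1$. Then step $t$ is congested and $h_t-1\le f_k-t$. Call port $q$ *live* if session $j(q)$ starts no later than $t$. Every session $j>k$ has $f_j\ge t$, so exactly $R_t(k)$ ports are live.

*Live ports.* LQD transmits from $q$ throughout $[t,f_{j(q)})$, so $g_q\le p_q$. We claim that
$$g_q+x_q(t)-y_q(t)\le p_q+h_t-1. \tag{8}$$
This is immediate unless $x_q(t)=h_t$ and $y_q(t)=0$. In that case step $t$ contributes $-1$ to the gain. Then $g_q\le p_q-1$, and (8) holds again.

*Other ports.* Let $f(q)$ be the last step of the session of $q$ that contains $t$. We have $f(q)\le f_k$, since otherwise this session would be major with index greater than $k$. We claim that
$$g_q+x_q(t)-y_q(t)\le p_q+(f(q)-t')^+. \tag{9}$$

By Lemma 7, any loss after step $t$ belongs to a major session with index greater than $k$. So $q$ loses nothing after step $t$ and before session $j(q)$.

Let $s\ge t$ be an idle step of $q$ that precedes session $j(q)$. During $[t,s]$, LQD transmits its $x_q(t)$ stored packets and all packets that arrive for $q$ in $(t,s]$. OPT transmits at most $y_q(t)$ packets plus those same arrivals. So the gain over $[t,s]$ is at most $y_q(t)-x_q(t)$.

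If $f(q)\ge t'$, take $s=f(q)$. The gain over $[t',s]$ is at least $-(f(q)-t')$, which gives (9). If $f(q)<t'$, take the last such step $s$ before $t'$. Every idle step in $(s,t')$ is at least $f_{j(q)}$, so the gain over $(s,t')$ is at most $p_q$. This also gives (9).

*Summation.* LQD's buffer is full in step $t$, so $\sum_q(x_q(t)-y_q(t))\ge0$. Summing (8) and (9) gives
$$\sum_qg_q\le R_t(k)(f_k-t)+\sum_qp_q+\sum_{q\text{ not live}}(f(q)-t')^+ .$$
The first two terms are at most the first two terms of (7).

For the third term, fix a step $u\in[t',f_k)$. The $R_u(k)$ sessions with $j>k$ and $b_j\le u$ all transmit in step $u$. For each non-live port with $f(q)>u$, the session containing $t$ also transmits in step $u$, and it is not one of those sessions. So there are at most $n_u-R_u(k)$ such ports. Summing over $u$ gives the third term of (7). ∎

### 4.3 Weights for the checkpoints

Define $\lambda_K,\lambda_{K-1},\dots,\lambda_1$, in this order, by
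$$\bigl(1+R_{f_k}(k)\bigr)\lambda_k=c-\sum_{i=k+1}^{D(f_k)}\lambda_i . \tag{10}$$
Note that $D(f_k)\ge k$. Downward induction gives
$$\lambda_k\ge0\qquad\text{and}\qquad\sum_{i=k}^{D(f_k)}\lambda_i\le c. \tag{11}$$
Indeed, the right side of (10) equals $c$ for $k=K$. For $k<K$ it is nonnegative by the induction hypothesis, because $D(f_k)\le D(f_{k+1})$. Both parts of (11) then follow from (10).

Put $\Lambda_k=\lambda_1+\dots+\lambda_k$, with $\Lambda_0=0$, and put $\sigma_u=\Lambda_{D(u)}-\Lambda_{F(u)}$.

**Lemma 9.** For every step $u$ we have $\sigma_u\le c$. Moreover, for $0\le k\le D(u)$,
$$R_u(k)\,\bigl(c-\Lambda_{D(u)}+\Lambda_k\bigr)\le r_u\,(c-\sigma_u). \tag{12}$$

*Proof.* If $F(u)=D(u)$, then $\sigma_u=0$. Otherwise, apply (11) with $k=F(u)+1$. Since $u<f_k$, it gives $\sigma_u\le c$.

Let $\varphi(k)$ be the left side of (12). The right side is $\varphi(F(u))$. For $1\le k\le D(u)$ we have $b_k\le d_k\le u$, so $R_u(k-1)=R_u(k)+1$. Hence
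$$\varphi(k-1)-\varphi(k)=c-\sum_{i=k}^{D(u)}\lambda_i-\lambda_kR_u(k).$$
For fixed $k$, this expression is nonincreasing in $u$, and by (10) it vanishes at $u=f_k$. It is therefore nonnegative when $k>F(u)$ and nonpositive when $k\le F(u)$. So $\varphi$ attains its maximum at $F(u)$. ∎

### 4.4 Proof of Theorem 2

Choose $\theta$ uniformly from $[0,1)$. List each index $k\ge1$ once for every point of $\theta+\mathbb Z$ in the interval $(\Lambda_{k-1},\Lambda_k]$. Together with $k_0=0$, this gives the *checkpoints* $k_0\le k_1\le\dots\le k_m$.

Let $T$ be a step that is later than every $f_k$ and later than all transmissions of both algorithms. Apply Lemma 8 to each $k_i$, with $t'=d_{k_{i+1}}$ for $i<m$ and $t'=T$ for $i=m$. The left sides add up to
$$Z(T)=\mathrm{OPT}(I)-\mathrm{LQD}(I).$$

We collect the terms on the right sides that belong to a fixed step $u<T$. Let $k^*$ be the last checkpoint that is at most $D(u)$. Let $X$ be the number of checkpoints in $(F(u),D(u)]$, counted with multiplicity.

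- The first sums in (6) contribute $R_u(k^*)$.
- The second sums contribute $n_u$ for each checkpoint in $(F(u),D(u)]$ except the last one.
- The third sums contribute $-r_u$ if $X=0$, and nothing otherwise.

The total contribution of step $u$ is therefore
$$C_u=R_u(k^*)+(X-1)\,r_u+(X-1)^+(n_u-r_u).$$

The variable $X$ counts the points of $\theta+\mathbb Z$ in an interval of length $\sigma_u$. So $X\in\{\lfloor\sigma_u\rfloor,\lceil\sigma_u\rceil\}$, and
$$\mathbb EX=\sigma_u,\qquad \mathbb E(X-1)^+=(\sigma_u-1)^+\le c-1 .$$

Let $\Lambda_{D(u)}-\xi$ be the last point of $\theta+\mathbb Z$ that is at most $\Lambda_{D(u)}$. Then $\xi$ is uniform on $[0,1)$, and $\Lambda_{k^*}\ge\Lambda_{D(u)}-\xi$. This inequality also holds when $k^*=0$, since the point is then nonpositive. By (12),
$$R_u(k^*)\le \frac{r_u(c-\sigma_u)}{c-\xi}.$$
By (5), it follows that $\mathbb E R_u(k^*)\le r_u(c-\sigma_u)$. Hence
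$$\mathbb E\,C_u\le r_u(c-\sigma_u)+(\sigma_u-1)r_u+(c-1)(n_u-r_u)=(c-1)\,n_u .$$

Summing over $u$ gives $\mathrm{OPT}(I)-\mathrm{LQD}(I)\le(c-1)\,\mathrm{LQD}(I)$. ∎

## 5. Lower bounds

Both lower bounds use the following random instance. Fix the capacities and integers $d_1\ge\dots\ge d_N\ge0$. Assign the *ranks* $1,\dots,N$ to the ports by a uniformly random permutation. The port of rank $r$ receives $M_t$ packets in each step $t\le d_r$, and none afterwards. Within a step, packets are ordered by port number.

Fix a randomized batch algorithm $A$. Let $f_r$ be $d_r$ plus the expected number of packets that $A$ transmits from rank $r$ in step $d_r$ or later. Then $\mathbb E\,A(I)\le\sum_rf_r$.

**Lemma 10.** For $1\le r\le R\le N$,
$$r f_r+\sum_{j=r+1}^Rf_j\le M_{d_r}+R\,d_r . \tag{13}$$

*Proof.* Consider the queue lengths just before the transmission phase of step $d_r$.

Permuting the ranks $1,\dots,r$ among their ports does not change the input up to this moment. So these $r$ queues have the same expected length, and this length is at least $f_r-d_r$.

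A rank $j>r$ receives nothing after step $d_j$, and it transmits at most $d_r-d_j$ packets during $[d_j,d_r)$. So its expected length is at least $f_j-d_r$.

The lengths of the queues of ranks $1,\dots,R$ add up to at most $M_{d_r}$, which gives (13). ∎

Write $H_n=1+\frac12+\dots+\frac1n$.

### 5.1 Proof of Theorem 3

We let the number of flooded ports decay in proportion to $1/t$. Put
$$\phi=\frac1{c_*-1},\qquad \psi=\phi+1=c_*\phi .$$
Then $\phi>1$, and the equation defining $c_*$ is equivalent to
$$\psi\ln\psi-\psi+1=\phi\ln\phi. \tag{14}$$
Let
$$T=\frac{M-N}{\phi\ln\phi},\qquad d_r=\Bigl\lceil \frac Tr\Bigr\rceil .$$
Since $N\ge2$ and $M\ge N^2$, we have $T=\Theta(M)$.

**An offline schedule.** Put $\tau_r=\psi T/(r+1)$. At rank $r$, keep one packet in each step $t<d_r$, and keep $\lceil\tau_r-t\rceil^+$ packets in each step $t\ge d_r$.

In step 0 this schedule stores $N\le M$ packets. In a step $t\ge1$, every rank with $d_r\le t$ satisfies $r\ge T/t$. So the schedule stores at most
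$$N+\sum_{r\ge T/t}\Bigl(\frac{\psi T}{r+1}-t\Bigr)^+\le N+\int_{T/t}^{\psi T/t}\Bigl(\frac{\psi T}{s}-t\Bigr)ds=N+T(\psi\ln\psi-\psi+1)$$
packets. By (14), the last expression equals $M$.

The schedule therefore satisfies (1). It transmits at least $\tau_r$ packets from rank $r$, so
$$\mathrm{OPT}(I)\ge\psi T\,(H_N-1). \tag{15}$$

**The online algorithm.** Taking $R=r$ in (13) gives $f_r=O(T/r)$.

Next take $R=\min(N,\lfloor\phi r\rfloor)$. Then $Rd_r\le\phi T+N$, so the right side of (13) is at most $\phi T(1+\ln\phi)+2N$. Divide this inequality by $r$ and sum over $r=1,\dots,N$. The coefficient of $f_j$ on the left is
$$1+\sum_{j/\phi\le r<j}\frac1r\ \ge\ 1+\ln\frac{j}{\lceil j/\phi\rceil}\ \ge\ 1+\ln\phi-\frac\phi j .$$

We have $\sum_j f_j/j=O(T)$ and $NH_N=O(T)$. Dividing by $1+\ln\phi$ therefore yields
$$\mathbb E\,A(I)\le\sum_jf_j\le\phi T\,H_N+O(T).$$

Some assignment of ranks satisfies this bound, and (15) holds for every assignment. On that instance the ratio is at least
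$$\frac{\psi}{\phi}-O\Bigl(\frac1{\log N}\Bigr)=c_*-O\Bigl(\frac1{\log N}\Bigr).\qquad∎$$

### 5.2 Proof of Theorem 4

The upper bound was proved in Section 4. For the lower bound, let $L=N^2$ and $d_r=N-r$, and set
$$M_t=\begin{cases}N+L\min(t+1,N)&\text{if }t<L,\\ 1&\text{if }t\ge L.\end{cases}$$

Offline, keep one packet at rank $r$ before step $d_r$, and keep $(L-t)^+$ packets in each step $t\ge d_r$. Exactly $\min(t+1,N)$ ranks have $d_r\le t$, so this schedule is feasible. It gives $\mathrm{OPT}(I)\ge NL$.

For the online algorithm, $f_r\le L+1$ for every $r$. Lemma 10 with $R=N$ gives
$$rf_r+\sum_{j>r}f_j\le(N-r+2)L .$$

Let $m=\lceil N/e\rceil$. Multiply this inequality by $\frac m{r(r-1)}$ and sum over $m<r\le N$. For $j>m$, the coefficient of $f_j$ is
$$\frac m{j-1}+m\Bigl(\frac1m-\frac1{j-1}\Bigr)=1 .$$
Hence
$$\sum_{j>m}f_j\le L\bigl(N-m+1-m(H_N-H_m)\bigr).$$

Adding the first $m$ ranks, we obtain
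$$\mathbb E\,A(I)\le L\bigl(N+2-m(H_N-H_m)\bigr)=NL\Bigl(1-\frac1e+O\Bigl(\frac1N\Bigr)\Bigr).$$
So the ratio of $A$ is at least $e/(e-1)-O(1/N)$. ∎

## 6. The remaining question

By Theorem 1, the competitive ratio of LQD and the best deterministic ratio for the problem are the same number. Over all $M$ and $N$, this number lies between $1.5422$ and $1.5820$, and its exact value remains open. Theorem 4 shows that any improvement of the upper bound must use the fact that the capacity is constant over time.
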